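\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{known}{Dihedral rigidity theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Sharp stability in Gromov's dihedral theorem]{Sharp stability and low-regularity rigidity in Gromov's dihedral theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of Gromov's dihedral rigidity theorem for every convex polytope of dimension $n\ge3$. If the scalar curvature, mean curvature and angle inequalities fail by at most $\eps$, then the metric is $O(\eps^{1/2})$-close in $L^{2n/(n-2)}$ to a Euclidean polytope with the same facet normals. Both exponents are optimal, and the constant depends on the metric only through a bi-Lipschitz bound. We deduce dihedral rigidity for measurable and continuous limit metrics, and for $C^0\cap W^{1,n}$ metrics with nonnegative distributional curvature. The same boundary value problem shows, in all dimensions $n\geq 3$, that lower scalar curvature bounds are preserved under uniformly bi-Lipschitz convergence in measure. This answers a question of Gromov.
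\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge3$ and let
\[
P=\bigcap_i\{u_i\le0\}\subset\R^n,\qquad u_i(x)=\la N_i,x\ra-b_i,\qquad |N_i|=1,
\]
be a compact convex polytope with $0$ in its interior. We assume that no inequality is redundant, so the sets $F_i=P\cap\{u_i=0\}$ are the facets. Write $i\sim j$ if $F_i\cap F_j$ has codimension two. The Euclidean metric is $g_0$.

For a smooth metric $g$ on $P$, let $R$ be the scalar curvature, $\nu_i=\nabla u_i/|\nabla u_i|$ the unit normals, and $H$ the mean curvature of the facets (with the sign that is positive for a ball). For $i\sim j$ the exterior angles are $\beta_{ij}=\arccos\la N_i,N_j\ra$ and $\beta^g_{ij}=\arccos g(\nu_i,\nu_j)$. The number
\[
\alpha(g)=\max_{i\sim j}\ \max_{F_i\cap F_j}\ (\beta_{ij}-\beta^g_{ij})_+
\]
is the largest amount by which an interior dihedral angle of $g$ exceeds the Euclidean one.

\subsection*{Known results}
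Gromov \cite{G1} conjectured the following statement.

\begin{known}
If $g$ is smooth, $R\ge0$, $H\ge0$ and $\alpha(g)=0$, then $g$ is flat, the facets are totally geodesic, and $g(\nu_i,\nu_j)=\la N_i,N_j\ra$ on $F_i\cap F_j$ for all $i,j$.
\end{known}

Li \cite{Li1,Li2} proved it for certain cones and prisms, and Brendle \cite{Br} under a matching angle hypothesis. Brendle and Wang \cite{BW}, following an outline of Gromov \cite{G2}, proved it when the dihedral angles of $P$ are at most $\pi/2$. Wang, Xie and Yu \cite{WXY1,WXY2} treated the general case, and more general spin manifolds, by index theory on polyhedral manifolds. Bi \cite{Bi} recently proved the theorem as stated by smooth approximation.

These results concern smooth metrics that satisfy the inequalities exactly. I know of no earlier stability estimate for the theorem, and of no version for general polytopes with nonsmooth metrics. For stability of the positive mass theorem and of torus rigidity, see \cite{DS,WZ,BX}.

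\subsection*{New results}
Let $\mathcal M_\Lambda$ be the set of smooth metrics on $P$ with $\Lambda^{-1}g_0\le g\le\Lambda g_0$. No derivative of $g$ is controlled. Define Perelman's eigenvalue with boundary term, and the \emph{deficit} of $g$, by
\begin{gather*}
\lambda(g)=\inf\Big\{\int_P(4|\nabla f|^2+Rf^2)+2\int_{\partial P}Hf^2\ :\ \int_Pf^2=1\Big\},\\
\eps(g)=\alpha(g)+\max\{-\lambda(g),0\}.
\end{gather*}
The hypotheses of the dihedral rigidity theorem imply $\eps(g)=0$. At each point, let $\SO(g)$ be the set of matrices $A$ with $A^TA=g$ and $\det A>0$. These are the orientation-preserving isometries from $(T_xP,g)$ to $\R^n$. Put $2^*=2n/(n-2)$.

\begin{mainthm}\label{A}
There is $C=C(P,\Lambda)$ with the following property. For every $g\in\mathcal M_\Lambda$ there are a convex polytope $P'=\bigcap_i\{\la N_i,y\ra\le b_i'\}$, with the same facet normals as $P$, and a $C$-Lipschitz map $\Phi:P\to\R^n$ such that
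\begin{equation}\label{main}
\big\|\dist(d\Phi,\SO(g))\big\|_{L^{2^*}(P)}+\sum_i\big\|\la N_i,\Phi\ra-b_i'\big\|_{L^2(F_i)}\le C\,\eps(g)^{1/2}.
\end{equation}
In particular $\|\Phi^*g_0-g\|_{L^{2^*}}\le C\eps(g)^{1/2}$. If $\eps(g)=0$, all conclusions of the dihedral rigidity theorem hold. For every $P$ and every $\Lambda>1$, the estimate \eqref{main} becomes false if either of the exponents $1/2$ and $2^*$ is increased.
\end{mainthm}

The estimate also holds with $\eps(g)$ replaced by the scale-invariant quantity
\[
\eps'(g)=\|R_-\|_{L^{n/2}(P)}+\|H_-\|_{L^{n-1}(\partial P)}+\alpha(g).
\]
Indeed, the Sobolev and trace inequalities give $\int_PR_-f^2+2\int_{\partial P}H_-f^2\le C\eps'\|f\|_{H^1}^2$, so $\eps\le C\eps'$ when $\eps'$ is small. When $\eps'$ is not small, take $\Phi=\mathrm{id}$.

Because the constant is uniform, rigidity passes to very weak limits.

\begin{mainthm}\label{B}
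Let $g_k\in\mathcal M_\Lambda$ and $\eps(g_k)\to0$.
\begin{enumerate}
\item After translations, a subsequence of the maps $\Phi_k$ constructed for Theorem \ref{A} converges uniformly to a bi-Lipschitz homeomorphism $\Phi$ from $P$ onto a convex polytope $P'$. It maps each $F_i$ onto a facet with outer normal $N_i$.
\item If $g_k$ converges in measure to a measurable metric $g$, then $g=\Phi^*g_0$ almost everywhere. If this $g$ is continuous, then $\Phi$ is an isometry from the length space $(P,g)$ onto $P'$.
\end{enumerate}
\end{mainthm}

In Section \ref{sobolev} we show that the functional
\[
\mathcal S_g(\phi)=\int_PR\,\phi+2\int_{\partial P}H\,\phi
\]
extends by continuity to metrics in $C^0\cap W^{1,n}(P)$. In the interior it is the distributional scalar curvature of Lee and LeFloch \cite{LL}. For smooth $g$ it is nonnegative exactly when $R\ge0$ and $H\ge0$.

\begin{maincor}\label{C}
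Let $g\in C^0\cap W^{1,n}(P)$ be a metric with $\alpha(g)=0$ and $\mathcal S_g(\phi)\ge0$ for all smooth $\phi\ge0$. Then $(P,g)$ is isometric to a Euclidean convex polytope, and $F_i$ corresponds to a facet with outer normal $N_i$.
\end{maincor}

Gromov used dihedral comparison to show that lower bounds on $R$ survive $C^0$ convergence \cite{G1}. He asked whether they survive convergence in measure, and suggested adding a uniform bi-Lipschitz bound \cite[\S3.1.3]{G2}. Mazurowski and Yao \cite{MY} showed that some extra hypothesis is necessary, and proved that the bi-Lipschitz bound suffices to preserve $R\ge0$ when $n=3$. For $n\ge4$ the best result I know, due to Lee (see \cite[\S1]{MY}), requires bi-Lipschitz constants close to $1$. The following local companion of Theorem \ref{B} removes these restrictions.

\begin{mainthm}\label{D}
Let $g_k$ and $g$ be smooth metrics on an $n$-manifold, with $g_k\to g$ locally in measure. Suppose that $g_k$ and $g_k^{-1}$ are bounded in $L^p_{\rm loc}$ for some $p>n^2/2$. If $R_{g_k}\ge\kappa$ for a continuous function $\kappa$ and all $k$, then $R_g\ge\kappa$.
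\end{mainthm}

This covers every uniformly bi-Lipschitz sequence. For $p>n^2/2$ it also answers the question on $L^p$ convergence without an entropy bound posed in \cite[\S1.1]{MY}.

\subsection*{Method and credit}
The boundary value problem is Brendle's \cite{Br}. The rounding of edges comes from \cite{BW,Bi}. The contraction of the boundary map towards a radial field, with a logarithmic cutoff near the faces of codimension three, is due to Bi \cite{Bi}. Almost parallel spinors were used for stability by Bray and Finster \cite{BF}. Theorem \ref{D} uses a Callias potential, as in \cite{CZ,WXY3}, modelled on the harmonic oscillator.

There are four new steps.
\begin{itemize}
\item An angle excess is negative curvature concentrated in codimension two, which an $H^1$ estimate cannot absorb. We contract the boundary map along all of $\partial P$. This converts the excess into a mean curvature error of the same size.
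\item We extract an almost parallel frame from the spinor using only scalar Sobolev inequalities, so that no derivative of $g$ enters the constants.
\item We recover convexity of the limit from a weak divergence identity.
\item We detect $R$ by a sharp scalar eigenvalue inequality whose other coefficients contain no derivative of $g$.
\end{itemize}

\subsection*{Conventions}
In Sections \ref{spinor}--\ref{limits}, $C$ depends only on $P$ and $\Lambda$, while $C_g$ may also depend on $g$. Integrals without a displayed measure use $g$. For $g\in\mathcal M_\Lambda$, the $L^p$ and $H^1$ norms of functions for $g$ and for $g_0$ are uniformly equivalent. The sum of the singular values of a linear map is written $\|\cdot\|_{\tr}$.

\section{The Dirac operator on a smooth convex domain}

Let $m=2^{\lfloor n/2\rfloor}$ and let $\gamma:\R^n\to\operatorname{End}(\mathbb C^m)$ be an irreducible Clifford representation, with $\gamma(v)^*=-\gamma(v)$ and $\gamma(v)^2=-|v|^2$. Only scalars commute with all $\gamma(v)$. Put $\Gamma=\gamma(E_1)\cdots\gamma(E_n)$, where $E_l$ is the standard basis.

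Given a metric $g$ on a convex domain, trivialize the spinor bundle $S$ by the frame $g^{-1/2}E_l$. Clifford multiplication is then $c(Y)=\gamma(g^{1/2}Y)$. A section $s$ of $\operatorname{Hom}(\mathbb C^m,S)$ is a matrix-valued function, on which $c$, the spin connection $\nabla$ and the Dirac operator $D$ act from the left. We use the inner product $\la s,s'\ra=m^{-1}\operatorname{Re}\tr(s^*s')$. Let
\[
\mathcal E=\{s:\Gamma s=s\Gamma\},\qquad \mathcal E'=\{s:\Gamma s=(-1)^{n-1}s\Gamma\}.
\]
For odd $n$ both spaces consist of all matrices. In every dimension $\nabla$ preserves them, and left or right multiplication by $\gamma(v)$ interchanges them.

\begin{lemma}\label{dirac}
Let $\Omega\subset\R^n$ be a compact convex domain with smooth boundary $\Sigma$, a smooth metric $g$, and outer unit normal $\nu$. Let $N:\Sigma\to S^{n-1}$ be smooth of degree one, and let $\Psi:\Omega\to\R^n$ be smooth. There is a nonzero $s\in C^\infty(\Omega;\mathcal E)$ with $Ds+s\gamma(\Psi)=0$ in $\Omega$ and $c(\nu)s=s\gamma(N)$ on $\Sigma$. It satisfies
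\begin{multline}\label{callias}
\int_\Omega\Big(|\nabla s|^2+\big(\tfrac14R+|\Psi|^2-\|d\Psi\|_{\tr}\big)|s|^2\Big)\\
+\int_\Sigma\Big(\tfrac12\big(H-\|dN\|_{\tr}\big)+\la\Psi,N\ra\Big)|s|^2\le0.
\end{multline}
\end{lemma}

\begin{proof}
For odd $n$ and $\Psi=0$ this is \cite[Propositions 2.9 and 2.15]{Br}. We follow the same method.

Put $\chi s=-c(\nu)s\gamma(N)$, so that the boundary condition reads $\chi s=s$. The map $\chi$ is a self-adjoint involution preserving $\mathcal E$ and $\mathcal E'$. It commutes with $c(\nu)$ and anticommutes with $c(\xi)$ for $\xi\in T\Sigma$. Let $\mathcal B=\sum_{l<n}c(\nu)c(e_l)\nabla_{e_l}$, where $e_l$ is an orthonormal frame of $T\Sigma$. The Lichnerowicz formula gives
\[
\int_\Omega\big(|\nabla s|^2+\tfrac14R|s|^2-|Ds|^2\big)=\int_\Sigma\la\mathcal Bs,s\ra .
\]
Since $\sum_lc(e_l)c(\nabla_{e_l}\nu)=-H$, the product rule gives
\[
\mathcal B\chi s+\chi\mathcal Bs=-H\chi s-\sum_{l<n}c(e_l)\,s\,\gamma(dN(e_l)).
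\]
Pair this with $s$, choosing the frame so that $\sum_l|dN(e_l)|=\|dN\|_{\tr}$. If $\chi s=s$ or $\chi s=-s$ on $\Sigma$, we obtain
\begin{equation}\label{weitz}
\int_\Omega|Ds|^2\ge\int_\Omega\big(|\nabla s|^2+\tfrac14R|s|^2\big)+\frac12\int_\Sigma\big(H-\|dN\|_{\tr}\big)|s|^2.
\end{equation}
Right multiplication by $\gamma(\Psi)$ is skew-adjoint and commutes with $c$. Integration by parts therefore gives
\[
2\int_\Omega\la Ds,s\gamma(\Psi)\ra=\int_\Omega\sum_{l=1}^n\la s,c(e_l)s\gamma(d\Psi(e_l))\ra+\int_\Sigma\la c(\nu)s,s\gamma(\Psi)\ra .
\]
The first integrand on the right is at least $-\|d\Psi\|_{\tr}|s|^2$. If $\chi s=s$, the second equals $\la N,\Psi\ra|s|^2$. Together with \eqref{weitz}, this bounds the left side of \eqref{callias} by $\int_\Omega|Ds+s\gamma(\Psi)|^2$.

It remains to find a solution. As $\chi$ anticommutes with the symbol of $\mathcal B$, the condition $\chi s=s$ is a local elliptic boundary condition; see \cite[\S7]{BB} and \cite[\S2]{Br}. So $s\mapsto Ds+s\gamma(\Psi)$ is Fredholm from $\{s\in H^1(\Omega;\mathcal E):\chi s=s\}$ to $L^2(\Omega;\mathcal E')$, with smooth kernel. Its index does not change when $g$, $N$ and $\Psi$ are deformed. For $\Psi=0$ its cokernel consists of the smooth $\mathcal E'$-valued solutions of $Ds=0$ with $\chi s=-s$.

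Deform $g$ to $g_0$, $\Psi$ to $0$, and $N$ to the Euclidean Gauss map. Then $H=\|dN\|_{\tr}$ by convexity, so \eqref{weitz} shows that the kernel and cokernel consist of constant matrices. The Gauss map is onto. Hence the kernel consists of the scalars, and an element of the cokernel anticommutes with every $\gamma(v)$. Such an element satisfies $\Gamma s=(-1)^ns\Gamma$ and lies in $\mathcal E'$, so it vanishes. The index is therefore $1$.
\end{proof}

\section{An almost parallel spinor on the polytope}\label{spinor}

\begin{proposition}\label{almost}
There is $\eps_0=\eps_0(P,\Lambda)\in(0,1)$ such that, if $g\in\mathcal M_\Lambda$ and $\eps=\eps(g)\le\eps_0$, some $s\in H^1(P;\mathcal E)$ satisfies
\[
\int_P|s|^2=\operatorname{vol}_g(P),\qquad\int_P|\nabla s|^2\le C\eps,\qquad|c(\nu_i)s-s\gamma(N_i)|\le C\eps|s|\ \text{ on }F_i .
\]
\end{proposition}

\begin{proof}
The metric $g$ is fixed throughout. All errors with constants depending on $g$ will disappear in a limit.

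\emph{Step 1: a contraction.}
Let $X(x)=x/|x|$ and $\mu=\min_ib_i/(2\max_P|x|)\le\frac12$. Then $\la X,N_i\ra\ge\mu$ at points of $P$ where $u_i\ge-b_i/2$. For unit vectors $U,X$ with $\la U,X\ra\ge\mu$, and $t\in[0,1]$, set
\[
K(U,X,t)=\frac{(1-t)U+tX}{|(1-t)U+tX|}.
\]
Pairing with $U$ shows that the denominator is at least $1-t+\mu t\ge\mu$. Hence, in operator norm,
\begin{equation}\label{K}
|\partial_UK|\le\frac{1-t}{1-t+\mu t}\le1-\mu t,\qquad|\partial_XK|\le\frac t\mu,\qquad|\partial_tK|\le\frac2\mu .
\end{equation}
Put $\tau=\alpha(g)/(\mu\min_{i\sim j}\beta_{ij})$. We may assume $\tau\le\frac12$. For $k\ge1$ let $\tau_k=\tau+\frac1{2k}$. Then
\begin{equation}\label{strict}
(1-\mu\tau_k)\beta_{ij}<\beta_{ij}-\alpha(g)\le\beta_{ij}^g\qquad\text{on }F_i\cap F_j,\quad i\sim j.
\end{equation}

\emph{Step 2: rounding.}
Fix a smooth convex function $\varphi$ with $\varphi=0$ on $(-\infty,-1]$, $\varphi'>0$ on $(-1,\infty)$ and $\varphi(0)=1$. For small $\rho>0$ let
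\[
W_\rho=\sum_i\varphi(u_i/\rho),\qquad P_\rho=\{W_\rho\le1\},\qquad\Sigma_\rho=\partial P_\rho .
\]
The set $P_\rho$ is convex, and $\{\max_iu_i\le-\rho\}\subset P_\rho\subset P$. On $\Sigma_\rho$ we have $dW_\rho=\sum a_i\,du_i$, where the $a_i\ge0$ are not all zero, and $a_i=0$ if $u_i\le-\rho$. Thus $dW_\rho(X)\ge\mu\sum a_i>0$, and $\Sigma_\rho$ is smooth. Its second fundamental form is the restriction of
\[
|\nabla W_\rho|^{-1}\sum_i\big(\rho^{-2}\varphi''(u_i/\rho)\,du_i\otimes du_i+a_i\nabla^2u_i\big).
\]
This is a nonnegative form plus a form of norm at most $C_g$. Hence, uniformly in $\rho$,
\begin{equation}\label{shape}
0\le\|\nabla\nu\|_{\tr}\le H+C_g\qquad\text{on }\Sigma_\rho .
\end{equation}

The convex sets $P_\rho$ lie between two fixed balls centred at $0$. So the radial, positively homogeneous maps $P\to P_\rho$ are uniformly bi-Lipschitz. This gives uniformly bounded extension operators $H^1(P_\rho)\to H^1(P)$, and uniform trace inequalities
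\begin{equation}\label{trace}
\|f\|_{L^{\frac{2(n-1)}{n-2}}(\Sigma_\rho)}\le C\|f\|_{H^1(P_\rho)},\qquad\|f\|^2_{L^2(\Sigma_\rho)}\le C\|f\|_{L^2(P_\rho)}\|f\|_{H^1(P_\rho)} .
\end{equation}
Let $G_\rho=\bigcup_i\{x\in F_i:u_j(x)<-\rho\text{ for all }j\ne i\}$. Near $G_\rho$ the sets $P_\rho$ and $P$ coincide. As $\rho\to0$, the sets $G_\rho$ exhaust $\partial P$ up to a null set. The radial map fixes $G_\rho$, so the area of $\Sigma_\rho\setminus G_\rho$ tends to $0$.

\emph{Step 3: a cutoff in codimension three.}
Let $Z$ be the union of the faces of codimension three. Let $L$ range over their affine hulls, and let $d_L$ be the Euclidean distance to $L$. The function $r=(\sum_Ld_L^{-2})^{-1/2}$ satisfies $|dr|\le1$. Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, and put $\psi_k=\zeta(k^{-1}\log r)$. Then $\psi_k$ is smooth, equals $1$ near $Z$, tends to $0$ pointwise on $P\setminus Z$, and satisfies $|d\psi_k|\le Ck^{-1}\sum_Ld_L^{-1}$.

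Hardy's inequality in the three directions normal to $L$ reads $\int f^2d_L^{-2}dx\le4\int|df|^2dx$ for $f\in C_c^\infty(\R^n)$. For any hyperplane $\Pi$, integration along its normal lines then gives, with Euclidean measures,
\[
\int_\Pi\frac{f^2}{d_L}\le\int_{\R^n}\Big(\frac{2|f||df|}{d_L}+\frac{f^2}{d_L^2}\Big)\le8\int_{\R^n}|df|^2 .
\]
By extension and density,
\begin{equation}\label{hardy}
\int_{\partial P}|d\psi_k|f^2\le\frac Ck\|f\|^2_{H^1(P)}\qquad\text{for all }f\in H^1(P).
\end{equation}
Put $t_k=\tau_k+(1-\tau_k)\psi_k\in[\tau_k,1]$.

\emph{Step 4: the boundary map.}
Fix $k$, and let $J(x)=\{i:u_i(x)\ge-\rho\}$. If $\rho$ is small enough, then at each $x\in\Sigma_\rho$ with $r(x)\ge e^{-3k}$ one of the following holds:
\begin{itemize}
\item $J(x)=\{i\}$;
\item $J(x)=\{i,j\}$, where $i\sim j$ and $(1-\mu\tau_k)\beta_{ij}<\beta^g_{ij}(x)$.
\end{itemize}
This follows by compactness from \eqref{strict}, because a point of $\partial P\setminus Z$ lies either in one facet or in exactly two, and these two are adjacent.

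In the first case put $\bar N(x)=N_i$. In the second case $\nu$ is a nonnegative combination of $\nu_i$ and $\nu_j$, so
\begin{equation}\label{polar}
\nu=\cos(\sigma\beta^g_{ij})\,\nu_i+\sin(\sigma\beta^g_{ij})\,\nu_{ij},\qquad\nu_{ij}=\frac{\nu_j-\cos\beta_{ij}^g\,\nu_i}{\sin\beta^g_{ij}},
\end{equation}
for a unique $\sigma\in[0,1]$. Let $\bar N(x)$ be the point at distance $\sigma\beta_{ij}$ from $N_i$ on the shortest arc from $N_i$ to $N_j$. This is symmetric in $i$ and $j$.

For $y$ near $x$ we have $J(y)\subset J(x)$. So the same formula defines $\bar N$ near $x$, with $\sigma\in\{0,1\}$ where $J(y)$ has one element. The polar angle in \eqref{polar} is smooth, and hence so is $\bar N$. Also $\la\bar N,X\ra\ge\mu$, since $\bar N$ is a nonnegative combination of the $N_i$, $i\in J(x)$, whose coefficients have sum at least $1$.

The quantities $\nu_i$, $\nu_{ij}$ and $\beta^g_{ij}$ are smooth on $P$ and independent of $\rho$. Differentiating \eqref{polar} along $\Sigma_\rho$ therefore gives $\beta^g_{ij}|d\sigma|\le\|\nabla\nu\|_{\tr}+C_g$. Moreover $\|d\bar N\|_{\tr}=\beta_{ij}|d\sigma|$. By \eqref{shape}, in both cases
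\begin{equation}\label{Nbar}
(1-\mu\tau_k)\|d\bar N\|_{\tr}\le H+C_g .
\end{equation}

Define $N=K(\bar N,X,t_k)$ where $r>e^{-3k}$, and $N=X$ where $r<e^{-2k}$. The two definitions agree on the overlap, since $t_k=1$ there. The map $N:\Sigma_\rho\to S^{n-1}$ is smooth, and it has degree one because $\la N,X\ra>0$. By \eqref{K}, \eqref{shape} and \eqref{Nbar},
\begin{equation}\label{crude}
\|dN\|_{\tr}-H\le C_g(1+|d\psi_k|)\qquad\text{on }\Sigma_\rho .
\end{equation}
On $G_\rho\cap F_i$ we have $N=K(N_i,X,t_k)$, and thus
\begin{equation}\label{fine}
\|dN\|_{\tr}\le Ct_k+C|d\psi_k|\qquad\text{on }G_\rho .
\end{equation}
The constant in \eqref{fine} depends only on $P$ and $\Lambda$.

\emph{Step 5: passage to the limit.}
Choose $\rho_k\to0$ so fast that Step 4 applies and
\[
(1+\sup|d\psi_k|)\operatorname{area}(\Sigma_{\rho_k}\setminus G_{\rho_k})^{1/(n-1)}\to0 .
\]
Let $s_k$ be given by Lemma \ref{dirac} on $P_{\rho_k}$ with $\Psi=0$. Normalize it to have $L^2$ norm $1$, and extend it to $P$. In \eqref{callias}, use \eqref{crude}, H\"older's inequality and \eqref{trace} on $\Sigma_{\rho_k}\setminus G_{\rho_k}$. On $G_{\rho_k}$ use \eqref{fine} and \eqref{hardy}. The result is
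\[
\int_{P_{\rho_k}}\big(|\nabla s_k|^2+\tfrac14R|s_k|^2\big)+\frac12\int_{G_{\rho_k}}(H-Ct_k)|s_k|^2\le o(1)\|s_k\|^2_{H^1(P_{\rho_k})}.
\]
The functions $R$ and $H|_{\partial P}$ are bounded, so the second inequality in \eqref{trace} gives $\|s_k\|_{H^1(P)}\le C_g$ for large $k$. A subsequence converges weakly in $H^1(P)$, and strongly in $L^2(P)$ and $L^2(\partial P)$, to some $s$ of $L^2$ norm $1$. We have $Ds=0$, so $s$ is smooth in the interior. Since $t_k\to\tau$ almost everywhere on $\partial P$,
\[
c(\nu_i)s=s\,\gamma(K(N_i,X,\tau))\qquad\text{on }F_i .
\]
As $|K(N_i,X,\tau)-N_i|\le2\tau/\mu\le C\eps$, this gives the asserted boundary estimate. Lower semicontinuity on compact subsets of the interior gives
\begin{equation}\label{energy}
\int_P\big(|\nabla s|^2+\tfrac14R|s|^2\big)+\frac12\int_{\partial P}H|s|^2\le C\alpha(g)\int_{\partial P}|s|^2 .
\end{equation}

\emph{Step 6: the uniform estimate.}
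For any orthonormal frame, $Ds=0$ implies $|\nabla_1s|^2\le(n-1)\sum_{l\ge2}|\nabla_ls|^2$. Taking $e_1$ along $\nabla|s|$ gives the refined Kato inequality $|\nabla|s||^2\le\frac{n-1}n|\nabla s|^2$. Use $|s|$ as a test function for $\lambda(g)$. By \eqref{energy} and the scalar trace inequality,
\[
\lambda(g)\int_P|s|^2+\frac4n\int_P|\nabla s|^2\le C\alpha(g)\int_P\big(|\nabla s|^2+|s|^2\big).
\]
For small $\eps_0$ this yields $\int_P|\nabla s|^2\le C\eps\int_P|s|^2$. Finally, rescale $s$.
\end{proof}

\section{From the spinor to an almost isometry}\label{frame}

In this section $g\in\mathcal M_\Lambda$, $\eps=\eps(g)\le\eps_0$, and $\delta=\eps^{1/2}$.

\begin{proposition}\label{fields}
There are $H^1$ vector fields $Y_v$ on $P$, depending linearly on $v\in\R^n$, with $|Y_v|\le C|v|$ and the following properties. Let $\omega$ be the $\R^n$-valued $1$-form with $\la v,\omega\ra=g(Y_v,\cdot)$. Then, for $|v|=1$ and all $i$,
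\begin{gather}
\|\nabla Y_v\|_{L^2(P)}+\|\dist(\omega,\SO(g))\|_{L^{2^*}(P)}\le C\delta,\label{Yint}\\
\|Y_{N_i}-\nu_i\|_{L^2(F_i)}+\|g(Y_v,\nu_i)-\la v,N_i\ra\|_{L^2(F_i)}\le C\delta.\label{Ybd}
\end{gather}
\end{proposition}

\begin{proof}
Take $s$ from Proposition \ref{almost}. The Poincar\'e inequality for $|s|$ and the normalization give $\||s|-1\|_{L^2}\le C\delta$. Replace $s$ by $s/\max\{1,|s|\}$. This preserves the last estimate, the gradient estimate and the boundary estimate, and now $|s|\le1$.

First we show that $s$ is almost unitary. The matrix-valued function $z=s^*s$ satisfies $|dz|\le C|\nabla s|$. So $\|z-\bar z\|_{H^1}\le C\delta$, where $\bar z$ is its mean. On $F_i$ we have $s^*c(\nu_i)s=z\gamma(N_i)+O(\eps)$. The left side is skew-Hermitian, so $[z,\gamma(N_i)]=O(\eps)$ there. The trace inequality gives $|[\bar z,\gamma(N_i)]|\le C\delta$ for all $i$. The $N_i$ span $\R^n$, so the kernel of the linear map $A\mapsto([A,\gamma(N_i)])_i$ consists of the scalars. Also $m^{-1}\tr\bar z$ is the mean of $|s|^2$, which is $1+O(\delta)$. Therefore
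\begin{equation}\label{unitary}
\|z-I\|_{H^1}\le C\delta .
\end{equation}
Note that $|ss^*-I|=|z-I|$, because $ss^*$ and $s^*s$ have the same eigenvalues.

Next we show that conjugation by $s$ almost preserves vectors. The map $c:TP\to\operatorname{End}(S)$ is a parallel isometric embedding. Decompose
\[
s\gamma(v)s^*=c(Y_v)+T_v,\qquad T_v\perp c(TP).
\]
Then $|Y_v|+|T_v|\le C|v|$ and $|\nabla Y_v|+|\nabla T_v|\le C|v||\nabla s|$. On $F_i$ we have $s\gamma(N_i)s^*=c(\nu_i)ss^*+O(\eps)$. By \eqref{unitary},
\[
\|Y_{N_i}-\nu_i\|_{L^2(F_i)}+\|T_{N_i}\|_{L^2(F_i)}\le C\delta .
\]
Apply the scalar inequality $\|f\|_{H^1(P)}\le C(\|df\|_{L^2(P)}+\|f\|_{L^2(F_i)})$ to $f=|T_{N_i}|$. We find that the bounded function
\[
h=|z-I|+\sum_i|T_{N_i}|\qquad\text{satisfies}\qquad\|h\|_{H^1(P)}\le C\delta .
\]
Since the $N_i$ span $\R^n$, we have $|T_v|\le C|v|h$ for every $v$.

For unit vectors $v,w$ it follows that $c(Y_v)c(Y_w)=s\gamma(v)\gamma(w)s^*+O(h)$. Symmetrizing gives
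\begin{equation}\label{gram}
g(Y_v,Y_w)=\la v,w\ra+O(h).
\end{equation}
In the same way, using $s\Gamma=\Gamma s$,
\[
c(Y_{E_1})\cdots c(Y_{E_n})=s\Gamma s^*+O(h)=\Gamma+O(h).
\]
Where $h$ is below a small fixed constant, \eqref{gram} puts $(Y_{E_l})$ within $Ch$ of an orthonormal basis. The Clifford product of that basis is $\Gamma$ or $-\Gamma$ according to its orientation, so the orientation is positive. Thus $\dist(\omega,\SO(g))\le Ch$ at these points. At all other points the same bound holds because $\omega$ is bounded. The Sobolev inequality for $h$ now gives \eqref{Yint}. The remaining part of \eqref{Ybd} follows from \eqref{gram} on $F_i$, with $w=N_i$, and the trace inequality for $h$.
\end{proof}

\subsection*{The case $\eps(g)=0$}
Here the fields $Y_{E_l}$ are parallel and orthonormal. They are smooth up to $\partial P$, by parallel transport along rays from $0$. So $g$ is flat. On $F_i$ the normal $\nu_i$ equals the parallel field $Y_{N_i}$. Hence $F_i$ is totally geodesic, and $g(\nu_i,\nu_j)=\la N_i,N_j\ra$ on $F_i\cap F_j$.

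\subsection*{Proof of \eqref{main} for $\eps(g)\le\eps_0$}
We use two Euclidean results on the convex domain $P$.
\begin{itemize}
\item Every closed $2$-form $\xi\in L^2$ equals $d\eta$ for a $1$-form $\eta$ with $\|\eta\|_{H^1}\le C\|\xi\|_{L^2}$ \cite{CM}.
\item For $1\le p<\infty$, $u\in W^{1,p}(P;\R^n)$ and $M>0$, there is a $CM$-Lipschitz map $\tilde u$ with $\|du-d\tilde u\|^p_{L^p}\le C\int_{\{|du|>M\}}|du|^p\,dx$, where $C=C(P,p)$ \cite[Proposition A.1]{FJM}.
\end{itemize}
The Levi-Civita connection is torsion-free, so \eqref{Yint} gives $\|d\omega\|_{L^2}\le C\delta$. By the first result, $\omega=d\Phi_0+\eta$, where $\Phi_0\in H^2(P;\R^n)$ and the Euclidean $H^1$ norm of $\eta$ is at most $C\delta$. In particular
\[
\|\eta\|_{L^{2^*}(P)}+\|\eta\|_{L^2(\partial P)}\le C\delta .
\]
On vectors tangent to $F_i$ we have
\[
d\la N_i,\Phi_0\ra=g(Y_{N_i}-\nu_i,\cdot)-\la N_i,\eta\ra .
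\]
By \eqref{Ybd} and the Poincar\'e inequality on the convex set $F_i$, there are constants $b'_i$ with $\|\la N_i,\Phi_0\ra-b_i'\|_{L^2(F_i)}\le C\delta$.

Choose $M=M(P,\Lambda)\ge2\sup|\omega|$. On $\{|d\Phi_0|>M\}$ we have $|d\Phi_0|\le2|\eta|$. The second result, with $p=2^*$, gives a $C$-Lipschitz map $\Phi$ with $\|d\Phi-d\Phi_0\|_{L^{2^*}}\le C\delta$. Add a constant so that $\Phi$ and $\Phi_0$ have the same mean. Then $\|\Phi-\Phi_0\|_{L^2(\partial P)}\le C\delta$ and $\|d\Phi-\omega\|_{L^{2^*}}\le C\delta$. Together with \eqref{Yint}, this proves \eqref{main}. \qed

\medskip
We record one more property of $\Phi$. If $A\in\SO(g)$, its adjugate matrix is $\adj A=\sqrt{\det g}\,g^{-1}A^T$. Since $Y_v=g^{-1}\omega^Tv$, and $\omega$ and $d\Phi$ are bounded, we get
\[
\|\adj(d\Phi)v-\sqrt{\det g}\,Y_v\|_{L^2}\le C\delta|v|.
\]
Apply the divergence theorem to $\phi Y_v$, where $\phi$ is Lipschitz. By \eqref{Yint} and \eqref{Ybd},
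\begin{equation}\label{div}
\Big|\int_Pd\phi\big(\adj(d\Phi)v\big)\,dx-\sum_i\la v,N_i\ra\int_{F_i}\phi\,da_g\Big|\le C\delta\,|v|\,\|\phi\|_{W^{1,\infty}} .
\end{equation}

\section{Limits: proof of Theorem \ref{B}}\label{limits}

For large $k$, let $\Phi_k$ and $b_i^k$ be the maps and constants constructed in Section \ref{frame} for $g_k$. Translate so that $\Phi_k(0)=0$. Along a subsequence, $\Phi_k\to\Phi$ uniformly and weakly-$*$ in $W^{1,\infty}$, and $b_i^k\to b'_i$. We may also assume that the area densities of $g_k$ on $F_i$ converge weakly-$*$ in $L^\infty$ to functions $J_i\ge0$.

The minors of $d\Phi_k$ converge weakly-$*$ to those of $d\Phi$ \cite[Theorem 8.20]{Da}. By \eqref{main}, $\det d\Phi_k-\sqrt{\det g_k}\to0$ in $L^1$. So \eqref{main} and \eqref{div} give
\begin{gather}
\det d\Phi\ge\Lambda^{-n/2}\ \text{ a.e.},\qquad\la N_i,\Phi\ra=b_i'\ \text{ on }F_i,\label{lim1}\\
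\int_Pd\phi\big(\adj(d\Phi)v\big)\,dx=\sum_i\la v,N_i\ra\int_{F_i}\phi J_i\,da_{g_0}\label{lim2}
\end{gather}
for all Lipschitz $\phi$ and all $v$. Put $P'=\bigcap_i\{\la N_i,y\ra\le b_i'\}$. This set is bounded because $P$ is.

\emph{Step 1: the fibres of $\Phi$ are finite.}
The set $\Phi(\partial P)$ lies in finitely many hyperplanes. Off these hyperplanes the degree $\deg(\Phi,P,y)$ is locally constant, and hence bounded. Since $\det d\Phi>0$ almost everywhere, the degree equals $\#\Phi^{-1}(y)$ for almost every $y$. The area formula and \eqref{lim1} then give $|\Phi^{-1}(A)|\le C'|A|$ for every Borel set $A$, with $C'$ independent of $A$.

Suppose $\Phi^{-1}(y)$ contains $\ell$ distinct points. For small $r$, the set $\Phi^{-1}(B_r(y))$ then contains the intersections of $P$ with $\ell$ disjoint balls of radius $r/C$ centred in $P$. Comparing volumes bounds $\ell$.

\emph{Step 2: $\Phi(P)\subset P'$.}
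Let $p$ be a vertex of $P$. Its normal cone $\mathcal N_p$ is generated by the $N_i$ with $p\in F_i$. Take $w$ in the interior of $\mathcal N_p$ such that $\la w,\cdot\ra$ has a unique maximum point on the compact set $\Phi(P)$. Almost every $w$ has the latter property, since the support function of $\Phi(P)$ is differentiable almost everywhere.

By Step 1, $\la w,\Phi\ra$ attains its maximum at finitely many points. Let $q$ be one of them. Choose a closed ball $B$ centred at $q$ that contains no other maximum point and meets only facets through $q$. If $a$ is slightly below the maximum, then $\phi=1_B\,(\la w,\Phi\ra-a)_+$ is a nonzero Lipschitz function on $P$. Since $d\Phi\adj(d\Phi)=(\det d\Phi)I$, the identity \eqref{lim2} becomes
\[
w\int_{\{\phi>0\}}\det d\Phi\,dx=\sum_{i:\,q\in F_i}N_i\int_{F_i}\phi J_i\,da_{g_0}.
\]
So $w$ is a nonnegative combination of the normals at $q$. This means that $q$ maximizes $\la w,\cdot\ra$ on $P$, and hence $q=p$.

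By continuity, $\la w,\Phi\ra\le\la w,\Phi(p)\ra$ on $P$ for every $w\in\mathcal N_p$. Taking $w=N_i$ and a vertex $p\in F_i$ gives $\la N_i,\Phi\ra\le b_i'$.

\emph{Step 3: $\Phi$ is bi-Lipschitz onto $P'$.}
This step is in the spirit of Ball \cite{Ba}. The set $\Phi(P)$ has positive measure, so $P'$ has interior points. If $y$ is one, then both $\Phi(x)-y$ and $x$ have positive inner product with $N_i$ for $x\in F_i$. The linear homotopy between them gives $\deg(\Phi,P,y)=1$. So almost every $y\in P'$ has exactly one preimage $\Theta(y)$.

Let $\xi$ be a smooth vector field with compact support in the interior of $P'$. Then $\xi\circ\Phi$ vanishes near $\partial P$. The Piola identity gives $\Div(\adj(d\Phi)\,\xi\circ\Phi)=\det d\Phi\,(\Div\xi)\circ\Phi$ in the sense of distributions. Therefore
\[
\int_{P'}\Theta\Div\xi\,dy=\int_Px\,(\Div\xi)(\Phi)\det d\Phi\,dx=-\int_P\adj(d\Phi)\,\xi(\Phi)\,dx .
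\]
By \eqref{lim1} and the area formula, the right side has norm at most $C\|\xi\|_{L^1(P')}$. Thus $\Theta$ has bounded weak derivatives, and it has a Lipschitz representative on the convex set $P'$. Preimages of null sets under $\Phi$ are null, by Step 1. So $\Phi\circ\Theta=\mathrm{id}$ and $\Theta\circ\Phi=\mathrm{id}$ almost everywhere, and hence everywhere.

The face $F_i'=P'\cap\{\la N_i,y\ra=b_i'\}$ contains the $(n-1)$-dimensional set $\Phi(F_i)$, so it is a facet. We have $\Phi(\partial P)=\partial P'$, and a relative interior point of $F'_i$ lies in no other $F'_j$. Hence $\Phi(F_i)=F_i'$. This proves (1).

\emph{Step 4: the limit metric.}
Suppose that $g_k\to g$ in measure. We use Reshetnyak's argument. For each fixed $v$, \eqref{main} gives $|d\Phi_k(v)|\to|v|_g$ in $L^1$. By weak lower semicontinuity on each measurable subset, $\Phi^*g_0\le g$ almost everywhere. Weak continuity of the determinant gives $\det d\Phi=\sqrt{\det g}$. Two ordered positive definite forms with the same determinant are equal, so $\Phi^*g_0=g$.

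Now let $g$ be continuous, and fix $x_0\in P$. Equip $P$ with the constant metric $g(x_0)$. On small convex neighbourhoods of $x_0$ and $\Phi(x_0)$, the maps $\Phi$ and $\Theta$ then have Lipschitz constants arbitrarily close to $1$. Hence $\Phi$ carries $g$-lengths of curves to Euclidean lengths. This proves (2). \qed

\subsection*{Completion of the existence statement in Theorem \ref{A}}
Consider the condition that $\bigcap_i\{\la N_i,y\ra\le b'_i\}$ has interior points and has every $N_i$ as a facet normal. It is open in $(b_i')$, and we have just shown that it holds for every limit as above. Arguing by contradiction, we find $\eps_1(P,\Lambda)\in(0,\eps_0]$ such that it holds for the constants of Section \ref{frame} whenever $\eps(g)\le\eps_1$. If $\eps(g)>\eps_1$, take $P'=P$ and $\Phi=\mathrm{id}$, and enlarge $C$. \qed

\section{Optimality of the exponents}

Let $B$ be the unit ball and let $0\ne\psi\in C_c^\infty(B)$. Define a symmetric tensor $h$ by
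\[
h_{12}=h_{21}=\partial_3\psi,\qquad h_{13}=h_{31}=-\partial_2\psi,
\]
with all other entries zero. Then $\tr h=0$ and $\sum\partial_a\partial_bh_{ab}=0$, so the linearized scalar curvature of $h$ vanishes. Thus $g_t=g_0+th$ satisfies $|R|\le Ct^2$ for small $t>0$.

For small $\rho$ consider the metric $g_{t,\rho}(x)=g_t(x/\rho)$ on $P$. It is Euclidean near $\partial P$, it lies in $\mathcal M_\Lambda$ for small $t$, and $|R|\le Ct^2\rho^{-2}1_{B_\rho}$. Split $f$ into its mean over $P$ and a remainder, and apply the H\"older and Sobolev--Poincar\'e inequalities to the remainder. This gives
\[
\int_P|R|f^2\le Ct^2\Big(\int_P|\nabla f|^2+\rho^{n-2}\int_Pf^2\Big).
\]
Hence, for $t$ below a threshold independent of $\rho$,
\begin{equation}\label{upper}
\eps(g_{t,\rho})\le Ct^2\rho^{n-2}.
\end{equation}

We claim that, for small $t$, every $\Phi\in H^1(B;\R^n)$ satisfies
\[
e:=\|\dist(d\Phi,\SO(g_t))\|_{L^2(B)}\ge t/C .
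\]
We may assume $e\le t$. The rigidity estimate \cite[Theorem 3.1]{FJM} gives a constant rotation $Q$ with
\[
\|d\Phi-Q\|_{L^2(B)}\le C\|\dist(d\Phi,\SO(n))\|_{L^2(B)}\le Ct .
\]
Put $w=Q^T\Phi-x$. Then $d\Phi^Td\Phi=I+dw+dw^T+dw^Tdw$, and therefore
\[
\|th-dw-dw^T\|_{L^1(B)}\le C(e+t^2).
\]
The operator $k\mapsto\partial_2^2k_{11}+\partial_1^2k_{22}-2\partial_1\partial_2k_{12}$ annihilates $dw+dw^T$. It sends $h$ to $-2\partial_1\partial_2\partial_3\psi$, which is not identically zero. Pairing with a fixed test function gives $t\le C(e+t^2)$, and the claim follows.

By scaling and H\"older's inequality, for every $p\ge2$ and every Lipschitz $\Phi$,
\begin{equation}\label{lower}
\|\dist(d\Phi,\SO(g_{t,\rho}))\|_{L^p(P)}\ge C^{-1}t\rho^{n/p}.
\end{equation}
Compare \eqref{upper} and \eqref{lower}. Letting $t\to0$ with $\rho$ fixed excludes every power of $\eps$ above $1/2$. Letting $\rho\to0$ with $t$ fixed shows that the power $1/2$ requires $n/p\ge(n-2)/2$, that is, $p\le2^*$. The proof of Theorem \ref{A} is complete. \qed

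\section{Sobolev metrics: proof of Corollary \ref{C}}\label{sobolev}

We first construct the extension of $\mathcal S_g$. For smooth $g$,
\[
R\sqrt{\det g}=\partial_k\big(\sqrt{\det g}\,V^k\big)+(\text{terms quadratic in }\partial g),\qquad V^k=g^{ab}g^{kl}(\partial_ag_{bl}-\partial_lg_{ab}).
\]
On a facet, use affine coordinates adapted to it. Let $a,b$ now run over tangential directions only, and let $\bar g$ be the induced metric. Then
\[
g(V,\nu)=\bar g^{ab}\nu^l(\partial_ag_{bl}-\partial_lg_{ab}),\qquad2H=\bar g^{ab}\nu^l(\partial_lg_{ab}-2\partial_ag_{bl}).
\]
The normal derivatives cancel in the sum. Integration by parts gives
\begin{equation}\label{S}
\mathcal S_g(\phi)=\int_P\big(A_g(\partial g,\partial\phi)+B_g(\partial g,\partial g)\,\phi\big)\,dx-\sum_i\int_{F_i}\phi\,\bar g^{ab}\nu_i^l\,\partial_ag_{bl}\,da_g .
\end{equation}
Here $A_g$ and $B_g$ are bilinear, with coefficients that are smooth functions of the matrix $g$.

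Let $n'=n/(n-1)$, so that $W^{1,n'}(P)\subset L^{n/(n-2)}(P)$. By H\"older's inequality, the interior term in \eqref{S} is an element of $W^{1,n'}(P)^*$ that depends continuously on $g\in C^0\cap W^{1,n}$. For the same reason, multiplication by a smooth function of $g$ is a bounded operator on $W^{1,n'}(P)$ that depends continuously on $g$.

For the boundary term we use the following estimate, for smooth $u$ and a tangential derivative $\partial_a$:
\begin{equation}\label{pair}
\Big|\int_{F_i}w\,\partial_au\,da_{g_0}\Big|\le C\|u\|_{W^{1,n}(P)}\|w\|_{W^{1,n'}(P)} .
\end{equation}
It follows from three standard facts \cite[\S\S1.4--1.5]{Gr}. The traces of $u$ and $w$ lie in $W^{1-1/n,n}(F_i)$ and $W^{1/n,n'}(F_i)$. The derivative $\partial_a$ maps $W^{1-1/n,n}(F_i)$ boundedly to the dual of $W_0^{1/n,n'}(F_i)$. Finally, $W_0^{1/n,n'}(F_i)=W^{1/n,n'}(F_i)$, because $n'/n<1$ for $n\ge3$.

Thus $g\mapsto\mathcal S_g\in W^{1,n'}(P)^*$ extends continuously to metrics in $C^0\cap W^{1,n}$.

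Let $g$ be as in Corollary \ref{C}. Dilation and mollification give smooth metrics $g_k\to g$ in $C^0\cap W^{1,n}(P)$. They lie in a fixed $\mathcal M_\Lambda$, and $\alpha(g_k)\to0$. For smooth $f$ we have $\|f^2\|_{W^{1,n'}}\le C\|f\|_{H^1}^2$, so
\[
\mathcal S_{g_k}(f^2)\ge\mathcal S_g(f^2)-o(1)\|f\|^2_{H^1}\ge-o(1)\|f\|_{H^1}^2 .
\]
Hence $\lambda(g_k)\ge-o(1)$ and $\eps(g_k)\to0$. Theorem \ref{B} applies. \qed

\section{Convergence in measure: proof of Theorem \ref{D}}

Suppose that $R_g<\kappa$ at some point, which we may take to be interior. Use $g$-normal coordinates centred there, on a neighbourhood of the closure of a small ball $B=\{|x|<\rho\}$. We may assume that $R_g(0)<\kappa_0\le\kappa$ on $B$ for a constant $\kappa_0$, and that $g_k\to g$ almost everywhere.

Since $p>n^2/2$, we can choose an integer $\ell\ge2$ and a finite number $\sigma>n$ such that $\theta=\frac n2+\frac1{\ell-1}$ satisfies $\sigma\theta\le p$. Fix a smooth function $w\ge1$ on $B$ that equals $1$ near $0$ and $(\rho-|x|)^{-\ell}$ near $\partial B$. For $t\ge1$ set
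\[
\Psi(x)=t\,w(x)\,x,\qquad V=\tfrac14\kappa_0+|\Psi|^2-\|d\Psi\|_{\tr,g}.
\]
Define $V_k$ in the same way, using $g_k$. In Euclidean norms, $|d\Psi|\le Ct\,w^{1+1/\ell}$. In this section $C$ is independent of $k$ and $t$.

\emph{Step 1: the operator $-\Delta_g+V$ is positive for large $t$.}
Let $\Ric$ be the Ricci tensor of $g$ at $0$, regarded as a symmetric matrix. Put
\[
\eta=\frac{\kappa_0-R_g(0)}{8n}>0,\qquad A=-\tfrac14\Ric-\eta I .
\]
Choose $\zeta\in C_c^\infty(B)$ with $0\le\zeta<1$ away from $0$ and $\zeta=1-|x|^4$ near $0$. Consider the vector field $Y=\zeta\,(tx+Ax)$. The Taylor expansion of $g$ in normal coordinates gives
\[
\tr g^{-1/2}=n+\tfrac16\Ric(x,x)+O(|x|^3),\qquad\Div_gx=n-\tfrac13\Ric(x,x)+O(|x|^3).
\]
Near $0$ we have $\|d\Psi\|_{\tr,g}=t\tr g^{-1/2}$. By the Gauss lemma,
\[
|tx+Ax|_g^2=t^2|x|^2+2t\la x,Ax\ra+O(|x|^2).
\]
So, near $0$,
\begin{align*}
V+\Div_gY-|Y|_g^2&\ge\tfrac14\kappa_0+\tr A-t\big(\tfrac12\Ric(x,x)+2\la x,Ax\ra\big)-C(t|x|^3+|x|^2)\\
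&=n\eta+2\eta t|x|^2-C(t|x|^3+|x|^2).
\end{align*}
This is positive for $|x|\le r_0$, where $r_0>0$ is independent of $t$. For $|x|\ge r_0$ the function $\zeta$ is bounded away from $1$, and
\[
V+\Div_gY-|Y|^2_g\ge t^2|x|^2(w^2-\zeta^2)-Ctw^2\ge(C^{-1}t^2-Ct)\,w^2 .
\]
Fix $t$ so large that this is positive. Then $V>|Y|_g^2-\Div_gY$ throughout $B$. Since $Y$ has compact support, every nonzero $f\in H^1(B)$ satisfies
\begin{equation}\label{positive}
\int_B\big(|\nabla f|_g^2+Vf^2\big)\,dv_g>\int_B|\nabla f+fY|_g^2\,dv_g\ge0 .
\end{equation}

\emph{Step 2: the operators $-\Delta_{g_k}+V_k$ are not positive.}
Let $N=x/|x|$. Each $g_k$ is smooth on $\bar B$, while $\la\Psi,N\ra\to\infty$ at $\partial B$. So there are concentric balls $B_k\uparrow B$ on whose boundaries the boundary integrand in \eqref{callias}, computed for $g_k$, is nonnegative. Let $s_k$ be given by Lemma \ref{dirac} on $(\bar B_k,g_k)$, and put $f_k=|s_k|$. Kato's inequality and $R_{g_k}\ge\kappa_0$ give
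\begin{equation}\label{negative}
\int_{B_k}\big(|df_k|^2_{g_k}+V_kf_k^2\big)\,dv_{g_k}\le0,\qquad f_k\not\equiv0 .
\end{equation}

\emph{Step 3: passage to the limit.}
From now on constants may depend on the fixed $t$. Let $M_k=\max\{|g_k|,|g_k^{-1}|\}\ge1$, in operator norm. Then $W_k=M_k^\theta$ is bounded in $L^\sigma(B)$. We have
\[
|\Psi|^2\ge C^{-1}w^2-C,\qquad\|d\Psi\|_{\tr,g_k}\le Cw^{1+1/\ell}|g_k^{-1}|^{1/2}.
\]
Young's inequality therefore gives $(V_k)_-\le C(1+|g_k^{-1}|^{1+1/(\ell-1)})$. Diagonalizing $g_k$ shows that $\sqrt{\det g_k}$, $|g_k^{-1}|\sqrt{\det g_k}$ and $|g_k|/\sqrt{\det g_k}$ are all at most $M_k^{n/2}$. Consequently
\begin{equation}\label{weights}
(V_k)_-\sqrt{\det g_k}\le CW_k,\qquad|df|^2_{g_0}\le W_k\,|df|^2_{g_k}\sqrt{\det g_k}.
\end{equation}

Put $q=2\sigma/(\sigma+1)$ and $r=2\sigma/(\sigma-1)$. Since $1/q-1/r=1/\sigma<1/n$, the embedding $W^{1,q}(B)\subset L^r(B)$ is compact. Normalize $\|f_k\|_{L^r(B_k,dx)}=1$. By H\"older's inequality, \eqref{negative} and \eqref{weights},
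\[
\|df_k\|_{L^q(B_k,dx)}^2\le\|W_k\|_{L^\sigma}\int_{B_k}|df_k|^2_{g_k}\,dv_{g_k}\le C\|W_k\|_{L^\sigma}^2\le C .
\]
Extend $f_k$ to $B$ with bounded $W^{1,q}$ norm. A subsequence converges weakly in $W^{1,q}$, strongly in $L^r$ and almost everywhere to a function $f$ with $\|f\|_{L^r}=1$. We pass to the limit in \eqref{negative} term by term.
\begin{itemize}
\item The functions $1_{B_k}(V_k)_-\sqrt{\det g_k}$ are bounded in $L^\sigma$ and converge almost everywhere, so they converge weakly in $L^\sigma$. Also $f_k^2\to f^2$ in the dual space $L^{r/2}$. So the negative part of the potential term converges to a finite limit.
\item The positive part is lower semicontinuous, by Fatou's lemma.
\item By Egorov's theorem, $B$ is exhausted up to a null set by compact sets on which $g_k\to g$ uniformly. On each of them $df_k\rightharpoonup df$ in $L^2$. So the gradient term is lower semicontinuous.
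\end{itemize}
Thus $f\in H^1(B)$, $f\ne0$, and $\int_B(|\nabla f|_g^2+Vf^2)\,dv_g\le0$. This contradicts \eqref{positive}. \qed

\end{document}
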